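\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper, hmargin=2.5cm, vmargin={3cm, 3cm}]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\bM}{\mathbf M}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\pf}{\noindent{\em Proof}: }
\newcommand{\done}{\mbox{}\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{The number and the shapes of large nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the large nodal domains of a smooth isotropic Gaussian function on the plane have a scaling limit if the covariance is positive and decays like $|x|^{-a}$ with a sufficiently small $a>0$. The limit depends only on $a$. In particular, the number per unit area of nodal lines enclosing an area greater than $A$ is asymptotic to $z_a/A$, with a universal constant $z_a>0$.

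The argument uses no exact solvability. It rests on the fact that, near a pivotal saddle point, the two signs become indistinguishable at a power rate.
\end{abstract}

\maketitle

\section{Introduction}

Bogomolny and Schmit~\cite{BS} proposed to treat the nodal domains of a planar Gaussian function as the clusters of a critical percolation. Nazarov and Sodin proved a law of large numbers for the total number of nodal domains~\cite{NS1}. In~\cite{NS2} they bounded its variance from below by a comparison with a random loop model, for all smooth isotropic ensembles on the sphere whose correlations decay as some power of the distance.

The total number is dominated by the small domains. The central claim of the percolation picture concerns the large ones: after rescaling, their numbers and shapes should have a limit law that does not depend on the details of the ensemble. For a positive covariance decaying like $|x|^{-a}$, Weinrib~\cite{W} predicted the critical behaviour of independent percolation when $a>\frac32$, and a new universality class for each $a<\frac32$.

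The rigorous results known to us stop at bounds that are uniform in the scale. Box-crossing estimates for nodal lines were proved by Beffara and Gayet~\cite{BG} and by Muirhead and Vanneuville~\cite{MV} for rapidly decaying correlations, and by Muirhead~\cite{M} for a class of fields with an arbitrary $a>0$. In~\cite{M}, Muirhead raised the questions of whether the nodal set has a scaling limit, and whether it depends on $a$ alone. Scaling limits have been found for some other models with a special structure, such as percolation on the triangular lattice~\cite{Sm,CN}, the discrete Gaussian free field~\cite{SS} and, for crossing probabilities, Voronoi percolation~\cite{O}.

Here we answer both questions for all sufficiently small $a$. As a consequence, we obtain for nodal lines the law for enclosed areas that Cardy and Ziff~\cite{CZ} derived for critical percolation.

The result has clear limits. The admissible range of $a$ given by the proof is tiny. Oscillating covariances are not covered, so we say nothing new about random plane waves or spherical harmonics. We do not identify the limit, and we prove convergence of the regions bounded by the nodal lines, not uniform convergence of the lines as curves.

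\section{The set-up and the main result}

Let $f$ be a centred stationary Gaussian function on $\bR^2$ with covariance $K$. We say that $f$ is {\em of type $a$} if
\begin{enumerate}
\item $K$ is radial, $C^\infty$-smooth and strictly positive;
\item $K(x)=c|x|^{-a}+O(|x|^{-2-b})$ as $|x|\to\infty$, with some $c,b>0$.
\end{enumerate}
The standard example is the Cauchy covariance $K(x)=(1+|x|^2)^{-a/2}$.

A closed nodal line $\gamma$ is the outer boundary of exactly one nodal domain. The region $\Int\gamma$ enclosed by $\gamma$ is this domain with its holes filled. Let $\mathfrak M$ be the space of planar sets of finite area, modulo null sets, with the distance $|A\triangle A'|$. A {\em test function} is a bounded Lipschitz function $\chi\colon\mathfrak M\to\bR$ for which there is $\rho\ge1$ such that $\chi(A)=0$ unless $|A|\le\rho$ and $|A\cap\{|x|\le\rho\}|\ge1/\rho$. Put
\[
\cN_R(\chi)=\sum_\gamma\chi\bigl(R^{-1}\Int\gamma\bigr),
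\]
where the sum runs over the closed nodal lines of $f$.

\begin{theorem*}
There exist $a_0,\sigma>0$ with the following property. For each $0<a<a_0$ there is a point process $\cN^{(a)}$ on $\mathfrak M$ such that, for every $f$ of type $a$ and every test function $\chi$,
\[
\cN_R(\chi)\to\cN^{(a)}(\chi)\quad\text{in law},\qquad R\to\infty .
\]
The L\'evy--Prokhorov distance between the two laws is $O(R^{-\sigma})$, and the means converge as well. The process $\cN^{(a)}$ is invariant under translations, rotations and dilations.
\end{theorem*}

Test functions form a linear space, so the convergence is joint in $\chi$. The mean number per unit area of nodal lines that enclose an area greater than $A$ is
\[
\nu_f(A)=\bE\sum_{\gamma\colon|\Int\gamma|>A}\frac{|\Int\gamma\cap[0,1]^2|}{|\Int\gamma|}.
\]

\begin{corollary*}
For each $0<a<a_0$ there is $z_a\in(0,\infty)$ such that $A\,\nu_f(A)\to z_a$ as $A\to\infty$, for every $f$ of type $a$.
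\end{corollary*}

\section{Main steps in the proof}

After rescaling, $f$ is very close to $X+Y$. Here $X$ is a self-similar field cut off at a small scale $\e$, and $Y$ is an independent field of range $\e$ that carries all the individual features of $f$. Both existence and universality of the limit follow once we show that $Y$ can be removed at the cost of an error $\e^c$.

The derivative in $\lambda$ of a macroscopic statistic of $X+\lambda Y$ is an average of $Y(v)$ over saddle points $v$ at level zero from which four long nodal lines emanate. In Sections~6 and~7 we prepare bounds which show that the total mass of such saddles is moderate. The size of $Y$ is $\e^{-O(a)}$, so we need cancellation. In Section~8 we show that
\begin{itemize}
\item {\em at a typical scale around $v$, a fixed fraction of the mass is exactly invariant under the operation that changes the sign of the field near $v$ and turns it by a right angle.}
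\end{itemize}
This operation reverses $Y(v)$ and does not affect the large nodal domains. There are about $\log(1/\e)$ scales, so all but a fraction $\e^\beta$ of the mass cancels. The exponent $\beta$ does not depend on $a$, and therefore beats $\e^{-O(a)}$ when $a$ is small.

Several tools are borrowed. The use of the OSSS inequality with a decomposition into scales comes from~\cite{M}. Forgetting boundary conditions across annuli by separating the arms goes back to Kesten~\cite{K}; see also~\cite{GPS}. Finding good annuli around all points at once, and then forcing the geometry by adding large bumps, is a method from Liouville quantum gravity~\cite{GM}.

\section{Notation}

\begin{itemize}
\item $\Lambda(r)=[-r,r]^2$, and $\bD(r)$ is the disk of radius $r$ about the origin.
\item {\em Squares of generation $n$} are the sets $3^{-n}(z+\Lambda(\frac12))$, $z\in\bZ^2$. For such a square $Q$, we denote by $Q(t)$ the concentric square of half-side $t3^{-n}$. Thus $Q=Q(\frac12)$. We put $w_Q=w_n=3^{an/2}$.
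\item $N$ is a large integer and $\e=3^{-N}$. The abbreviation {\em w.o.p.} means ``outside an event of probability $O(\e^C)$ for every $C$''.
\item A {\em cluster} of a function $g$ in a set is a component of $\{g>0\}$ or of $\{g<0\}$ in that set. A {\em circuit} in an annulus is a Jordan curve separating its two boundary components.
\item In Sections 5--9, the constants $c,C$ and those implicit in $\lesssim$ {\em do not depend on $a$ or $N$}. We always assume that $a$ is small enough and that $N\ge N_0(a)$.
\end{itemize}

\section{Preliminaries}

\subsection{Layers}
Fix a smooth radial probability density $\psi$ supported in $\bD(\frac16)$. Write $\psi_r=r^{-2}\psi(\cdot/r)$, and similarly for other kernels. Put $q=\psi*\psi_{1/3}*\psi_{1/9}*\cdots$. This is a smooth radial probability density supported in $\bD(\frac14)$, and
\begin{equation}\label{div}
q_r=\psi_r*q_{r/3}.
\end{equation}
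Let $W$ be the white noise on $\bR^2\times(0,\infty)$ with intensity ${\rm d}y\,{\rm d}r/r$, and let
\[
X_I(x)=\iint_{r\in I}r^{1-a/2}q_r(x-y)\,W({\rm d}y,{\rm d}r).
\]
The covariance of $X_{[\rho,\infty)}$ is $K_\rho(x)=\int_\rho^\infty r^{-a}(q*q)(x/r)\,{\rm d}r/r$. It equals $c_a|x|^{-a}$ for $|x|\ge\rho$. The {\em layers} $X_n=X_{[3^{-n},3^{1-n})}$ are independent, and $X_n$ has the law of $w_nX_0(3^n\cdot)$. The value $X_n(x)$ uses only the noise within distance $\frac34 3^{-n}$ of $x$.

Let $W_i$ be further independent white noises on $\bR^2$. A field $Y=\sum_i\kappa_i*W_i$ is {\em admissible} if the kernels $\kappa_i$ are smooth, radial and supported in $\bD(\e)$, the covariance of $Y$ is non-negative, and
\[
\|Y(0)\|_{L^2}\le\e^{-2a},\qquad \|\nabla^jY(0)\|_{L^2}\le\e^{-7},\quad j\le3 .
\]
We regard $Y$ as one more layer, finer than all the others, and from now on $W$ denotes the whole noise. Put
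\[
F_n=X_n+\dots+X_N+Y,\qquad n\in\bZ\cup\{-\infty\},\ n\le N .
\]

\subsection{The lattice}
Let $\mu=\e^{10}$. We triangulate $\mu\bZ^2$ by the diagonals joining the vertices with an even sum of coordinates. This triangulation is invariant under the quarter-turn about any vertex. The centres of all our squares are vertices, and their boundaries contain no vertex.

By $\bar g$ we denote the piecewise linear interpolation of $g$. The Sobolev inequality and Gaussian concentration give $|\nabla F_n|\le\e^{-8}$ on $\Lambda(10/\e)$ w.o.p. Then $|F_n-\bar F_n|\le\e$ there. We suppress corrections of order $\mu$ to the sizes of rectangles and annuli.

\subsection{Sources and bumps}
A {\em source} is a square-integrable function $\theta$ on the space where $W$ lives. Its {\em field} is obtained by substituting $\theta$ for $W$. By the Cameron--Martin formula, the law of $W+\theta$ has density $\exp(W(\theta)-\frac12\|\theta\|^2)$. Hence
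\begin{equation}\label{CM}
\bP\{W\in E\}\ge e^{-\|\theta\|^2}\,\bP\{W+\theta\in E\}^2,\qquad
\frac{\rm d}{{\rm d}s}\Big|_{s=0}\bE\, G(W+s\theta)=\bE[G\,W(\theta)] .
\end{equation}

Given a bounded set $\Gamma$ and a layer $k$, let $\theta$ be a constant multiple of the indicator of the $3^{-k}$-neighbourhood of $\Gamma$ in that layer. For the right constant, its field $\varphi$ satisfies $0\le\varphi\le1$, equals $1$ on $\Gamma$, and vanishes at distance $2\cdot3^{-k}$ from $\Gamma$. We call $\varphi$ a {\em bump}, and $\zeta=W(\theta)/\|\theta\|$ its {\em coordinate}. Any field containing $X_k$ is the sum of $\zeta\varphi/\|\theta\|$ and a field independent of $\zeta$.

For a square $B$ of generation $n$ and $t\in\{\frac16,\frac12,\frac32\}$, we denote by $\varphi_{B,t}$ the bump of $B(t)$ in layer $n+2$. It vanishes outside $B(t+\frac29)$, and $\|\theta\|^{-1}$ is comparable to $w_B$.

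\subsection{Chains of squares}
Let $Q$ be a square of generation $n$. Its {\em inner noise} is the noise of $F_n$ located in $Q(100)$. Let $\cO(Q)$ be the $\sigma$-algebra generated by all the remaining noise. On $Q(99)$, the field $F_n$ is independent of $\cO(Q)$.

A {\em chain} is a sequence of squares $Q_0\supset Q_1\supset\cdots$ whose generations $n_j$ increase by $7$ at each step. The $\sigma$-algebras $\cO(Q_j)$ increase. The inner noise of $Q_{j+1}$ is part of the noise of $F_{n_j+7}$ located in $Q_j(\frac23)$, which we call the {\em core noise} of $Q_j$. The core noise does not affect the field outside $Q_j(1)$.

Suppose that $R_j\in\cO(Q_j)$, $E_j\in\cO(Q_{j+1})$, and $\bP(E_j\,|\,\cO(Q_j))\le p$ on $R_j$. Successive conditioning gives
\begin{equation}\label{chain}
\bP\{\text{at least $s$ of the $R_j$ occur, and $E_j$ occurs whenever $R_j$ does}\}\le p^s .
\end{equation}

\subsection{Coarse layers are rarely irregular}
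For a square $Q$ of generation $n$, let $\|h\|_Q$ be the least norm of a source in layer $n$ whose field differs from $h$ by a constant on $Q(99)$. This is a Hilbert seminorm, and $|\nabla h|\lesssim 3^nw_n\|h\|_Q$ on $Q(99)$.

\begin{lemma}\label{regular}
For every $A$ there is $L$ with the following property. For every chain of length $J$ and every $m\in\bZ\cup\{-\infty\}$, with probability at least $1-e^{-AJ}$, fewer than $J/4$ indices $j$ satisfy $\|\sum_{m\le k<n_j}X_k\|_{Q_j}>L$.
\end{lemma}

\pf
We first show that $\bE\|X_k\|_Q^2\lesssim9^{k-n}$ for $k<n$. By scaling, let $n=0$ and $k=-i$. The spectral density of $X_0$ is $S(\xi)=\int_1^3r^{2-a}\widehat q(r\xi)^2\,{\rm d}r/r>0$. The function $e_\xi(x)=e^{{\rm i}\xi\cdot x}$ is, on $Q(99)$, the field of the source $e_\xi(y)r^{1-a/2}\widehat q(r\xi)/S(\xi)$ restricted to $Q(100)$. This source is smooth in $\xi$, so $\|e_\xi\|_Q^2\lesssim|\xi|^2/S(\xi)$.

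By \eqref{div}, $S(3^i\xi)\lesssim(1+3^i|\xi|)^{-10}S(\xi)$. The spectral density of $X_{-i}$ is $3^{i(2-a)}S(3^i\xi)$. Therefore
\[
\bE\|X_{-i}\|_Q^2\lesssim9^i\int|\xi|^2(1+3^i|\xi|)^{-10}\,{\rm d}\xi\lesssim9^{-i}.
\]

Now put $Z_k=\sum_{j\colon n_j>k}\|X_k\|_{Q_j}$. These are independent seminorms of Gaussian vectors, with $\bE Z_k\lesssim1$ and $\sum_k\bE Z_k\lesssim J$. By the Gaussian tails of such seminorms, $\bE e^{Z_k}\le e^{C\bE Z_k}$. Hence $\bP\{\sum_kZ_k>LJ/4\}\le e^{CJ-LJ/4}$.
\done

\section{Circuits}

\begin{lemma}\label{RSW}
Let $|n|\le N$ and $s\ge1$. Consider a rectangle with sides between $3^{-n}/10$ and $10\cdot3^{-n}$, or an annulus $B(t+\frac12)\setminus B(t)$ with $B$ of generation $n$ and $1\le t\le4$. With probability at least $c(s)>0$, the rectangle is crossed in a prescribed direction, or the annulus contains a circuit, on which $F_n>sw_n$.
\end{lemma}

\pf
Call an edge of $\mu\bZ^2$ open if $F_n>-\e$ at both its ends. This percolation has all the symmetries of the square lattice. It is positively associated by Pitt's theorem~\cite{P}, since the covariance of $F_n$ is non-negative.

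By duality and symmetry, a lattice square centred at a vertex is crossed in $\{\bar F_n>0\}$ with probability $\frac12$. By the gradient bound, it has an open crossing with probability at least $\frac13$. K\"ohler-Schindler and Tassion~\cite[Theorem~1]{KT} proved that, for every symmetric positively associated bond percolation on $\bZ^2$, the probability of crossing a rectangle in the long direction is at least an increasing homeomorphism of $[0,1]$ applied to the probability of crossing it in the short direction. This homeomorphism depends only on the aspect ratio.

Together with positive association, this gives the required crossings and circuits in $\{F_n>-w_n\}$ with probability at least $c$. It remains to apply \eqref{CM} to $(s+1)w_n$ times a bump in layer $n$.
\done

\begin{lemma}[two arms]\label{twoarms}
There is $c_0\in(0,\frac1{10}]$ with the following property. Let $t\in\bR$, $x\in\bR^2$ and $\e\le r<s\le\min(3^{-m},\e^{-1})$. Let $V$ be a non-random function with $\|V\|_Q\le1$ for all squares of side at most $s$. Then the probability that a path in $\{|F_m+V-t|\le s^{-a/2}\}$ joins $x+\bD(r)$ to the complement of $x+\bD(s)$ is $\lesssim(r/s)^{c_0}$.
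\end{lemma}

\pf
Take a chain of squares containing $x$, of length $J\ge c\log(s/r)-C$, such that the path has to cross all the annuli $Q_j(\frac32)\setminus Q_j(1)$. Let $L$ be given by Lemma~\ref{regular} with $A=1$. Let $R_j$ be the event that the seminorm in that lemma is at most $L$.

On $R_j$, the $\cO(Q_j)$-measurable function $F_m-F_{n_j}+V-t$ has oscillation at most $Cw_{n_j}$ on the annulus. So either it or its negative is at least $-Cw_{n_j}$ there. By Lemma~\ref{RSW}, applied to $F_{n_j}$ or to $-F_{n_j}$, the path is blocked by a circuit with conditional probability at least $c$. By \eqref{chain}, the probability in question is at most $e^{-J}+(1-c)^{3J/4}$.
\done

For a square $B$ and a function $g$, let
\[
t_+(B)=\sup_\gamma\min_\gamma g,\qquad t_-(B)=\inf_\gamma\max_\gamma g,
\]
where $\gamma$ runs over the circuits in $B(\frac32)\setminus B(1)$. Note that two such circuits, taken for two squares with a common side, always intersect.

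\begin{lemma}\label{tight}
If $B$ has generation $0\le n\le\frac34N$ and $g=F_n$ or $\bar F_n$, then $\bE|t_\pm(B)|\lesssim w_n$.
\end{lemma}

\pf
Take a rectangle as in Lemma~\ref{RSW}, and let $T$ be the supremum of the levels $t$ for which $\{\bar F_n>t\}$ crosses it from left to right. A circuit can be assembled from four crossings, and it must meet any crossing of the annulus. So it suffices to prove that $\bE|T|\lesssim w_n$. By Lemma~\ref{RSW} and duality, $T$ takes each sign with probability at least $c$. Hence it suffices to bound $\bE|T-T'|$, where $T'$ is an independent copy.

Split the noise of layer $k$ into {\em cells} according to the squares of generation $k$. For $Y$ use generation $N$. Let $T^{(i)}$ be the value of $T$ after resampling the cell $i$. The OSSS inequality~\cite{OSSS} says that, if a randomized algorithm determines an event and reads the $i$-th independent coordinate with probability $\delta_i$, then the variance of the indicator is at most $\sum_i\delta_i\bP\{\text{resampling $i$ changes the indicator}\}$. Applying it to $\{T>t\}$ and integrating in $t$, we get
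\[
\bE|T-T'|\lesssim\sum_i\bigl(\sup_t\delta_i\bigr)\,\bE|T-T^{(i)}| .
\]

Our algorithm chooses a horizontal and a vertical lattice line uniformly at random. It evaluates the field on this cross, and follows all the level lines $\{\bar F_n=t\}$ that meet the cross. These lines cut the rectangle into regions. In each region, all points of the cross belong to a single cluster. This cluster touches the same sides of the rectangle as the region does. Indeed, a level line disjoint from the cross which cuts off a point of a side must have an end on that side. Every crossing meets the cross, so the event is determined.

A cell of layer $k$ is read only if it lies within distance $3^{-(n+k)/2}$ of the cross, or if a level line runs from its vicinity to about that distance. By Lemma~\ref{twoarms}, $\delta_i\lesssim3^{-c_0(k-n)/2}$.

Almost surely $T=F_n(x_T)$ for a unique vertex $x_T$. Join the noise $W_i$ of the cell to its copy $W_i'$ by the path $W_i\cos s+W_i'\sin s$, $0\le s\le\pi/2$. At every $s$ the noise has the original law and is independent of its velocity. So $\bE|T-T^{(i)}|\lesssim\bE\,\sigma_i(x_T)$, where $\sigma_i(x)$ is the standard deviation of the contribution of the cell at $x$. The sum of $\sigma_i(x)$ over the cells of a layer is $\lesssim w_k$, and for $Y$ it is $\lesssim\e^{-2a}$. Thus
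\[
\bE|T-T'|\lesssim\sum_{k\ge n}3^{-c_0(k-n)/2}w_k+\e^{c_0/8-2a}\lesssim w_n,
\]
provided that $a\le c_0/16$.
\done

\section{Long nodal lines are few and seldom touch}

In this section $Q$ is a square of generation $0\le n\le N/2$. We measure lengths in units of $3^{-n}$ and values of the field in units of $w_n$. The function $g$ is one of the following.
\begin{itemize}
\item[(i)] The interpolation of $F_n+h$, where $h$ is non-random and $\|h\|_Q\le L$. Constants may then depend on $L$.
\item[(ii)] The interpolation of $F_{-\infty}+V$, where $V$ is non-random and $\|V\|_B\le1$ for all squares $B$ of generation at least $n$.
\item[(iii)] $F_{-\infty}+E$, where $E$ is smooth, independent of the layers $X_k$ with $k\le N$, and w.o.p.\ at most $1$ in absolute value on $Q(99)$. Here we also assume that the zero set of $g$ is almost surely regular, and that the number of zeros of $g$ on $\partial Q(t)$, $t\le99$, has $L^4$-norm at most $\e^{-11}$.
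\end{itemize}
The last bound is automatic in cases (i) and (ii).

\subsection{Tame squares}
Call a square $B$ {\em tame} if $t_-(B)-t_+(B)\le Mw_B$ and the coordinate of $\varphi_B:=\varphi_{B,3/2}$ is at most $M$ in absolute value. If a positive cluster crosses $B(\frac32)\setminus B(1)$, then $t_-(B)\ge0$. Therefore,
\begin{itemize}
\item {\em for a tame $B$, adding $(M+1)w_B\varphi_B$ to $g$ joins all the positive clusters that meet $B(1)$ and leave $B(\frac32)$.}
\end{itemize}

\begin{lemma}\label{tame}
There is an absolute $M$ such that, for $\e^{1/10}\le\eta\le1$, outside an event of probability $O(\eta^{1000})$, every point of $Q(96)$ lies in a tame square with side between $\eta^2$ and $\eta$.
\end{lemma}

\pf
We may assume that $\eta$ is small; in case (i), that $\eta\le1/L$. There are $O(\eta^{-4})$ chains that start at side about $\eta$ and end at side about $\eta^2$. Their length is $J\ge c\log(1/\eta)$. Fix one of them, and apply Lemma~\ref{regular} to the random layers with a large $A$. If the seminorm in that lemma is not large at a square $B$ of the chain, then everything coarser than $B$, including $h$ or $V$, has oscillation $O(w_B)$ on $B(2)$. By Lemma~\ref{tight}, $B$ is then tame with conditional probability at least $1-p$, where $p\to0$ as $M\to\infty$. By \eqref{chain}, the chain has no tame square with probability at most $e^{-AJ}+p^{3J/4}$. Choose $A$ and then $M$ large enough. The field $E$ and the interpolation only increase $M$ by an absolute constant.
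\done

\begin{lemma}\label{merge}
Let $\Phi$ be a bump with source $\theta$. Let $\mathcal B$ be a family of squares with sides between $\eta^2$ and $\eta$ such that $\Phi=1$ on each $B(2)$. Let $G(g)$ be square-integrable, and suppose that it does not increase when a non-negative function supported in $\operatorname{supp}\Phi$ is added to $g$. Then
\[
\sum_{B\in\mathcal B}\bE\bigl[G(g)-G(g+(M+1)w_B\varphi_B);\ B\text{ is tame}\bigr]\lesssim\eta^{-1/4}\,\bigl|\bE[G\,W(\theta)]\bigr| .
\]
\end{lemma}

\pf
If $u$ is a non-increasing function of a standard normal variable $\zeta$, then
\[
\bE[u(\zeta)-u(\zeta+M');|\zeta|\le M]\le\int_{-M}^{M+M'}|{\rm d}u|\le C(M,M')\,\bigl(-\bE[\zeta u(\zeta)]\bigr).
\]
So the term of $B$ is $\lesssim-\bE[G\,W(\theta_B)]$, where $\theta_B$ is the source of $w_B\varphi_B$. Next,
\[
\sum_Bw_B\varphi_B\le C\eta^{-a}\log(2/\eta)\,\Phi\le C\eta^{-1/4}\Phi .
\]
By \eqref{CM}, the linear functional $\theta'\mapsto-\bE[G\,W(\theta')]$ is non-negative on the sources whose fields are non-negative and supported in $\operatorname{supp}\Phi$. Apply this to $C\eta^{-1/4}\theta-\sum_B\theta_B$.
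\done

\subsection{The number of crossings of an annulus}

\begin{lemma}\label{arms}
For $1\le t\le94$, the number of nodal lines of $g$ that cross $Q(t+1)\setminus Q(t)$ has a bounded second moment.
\end{lemma}

\pf
Let $k_i$ be the number of positive clusters in $\mathcal A_i=Q(t+3^{-i})\setminus Q(t)$ that cross this annulus. Then $k_i\le k_{i+1}$, and at most $2k_0$ nodal lines cross $\mathcal A_0$. We claim that, for $i\le N/10$,
\begin{equation}\label{rec}
\bE k_i^2\le C^{i+1}\bigl(1+(\bE k_{i+1}^2)^{0.999}\bigr).
\end{equation}
Since $\bE k_i^2\le\e^{-22}$ for all $i$, iterating \eqref{rec} gives
\[
\log(1+\bE k_0^2)\lesssim\sum_i(i+1)\,0.999^i+N\cdot0.999^{N/10}\lesssim1 .
\]

To prove \eqref{rec}, split according to the events $E_x=\{x\le k_{i+1}<2x\}$ with dyadic $x$. The values $x>\e^{-25}$ contribute $O(1)$ by the $L^4$-bound. The values $x\le C^{i+1}$ are harmless. For the remaining $x$, put $\eta=x^{-1/250}$. Then $\eta\ge\e^{1/10}$, and $\eta$ is much smaller than $3^{-i}$.

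Let $\Phi$ be the bump, in layer $n+i+3$, of the band $Q(t+\frac563^{-i})\setminus Q(t+\frac123^{-i})$. It vanishes on $\mathcal A_{i+1}$, and its source $\theta$ has norm at most $C^{i+1}$. Let $G$ be $\mathbf 1_{E_x}$ times the number of positive clusters of $\mathcal A_i$ that contain a crossing of $\mathcal A_{i+1}$. This $G$ satisfies the assumption of Lemma~\ref{merge}. Since $E_x$ is independent of $W(\theta)$,
\[
|\bE[G\,W(\theta)]|\le C^{i+1}x\,\bP(E_x).
\]

Let $\mathcal B$ consist of all the squares with sides between $\eta^2$ and $\eta$ for which $B(2)$ lies in the band. Let $l(B)$ be the number of positive clusters crossing $\mathcal A_i$ that meet $B$. For a tame $B$, the difference in Lemma~\ref{merge} is at least $\mathbf 1_{E_x}(l(B)-1)_+$. On the event of Lemma~\ref{tame}, each crossing cluster meets at least $c3^{-i}/\eta$ tame squares of $\mathcal B$. Since $|\mathcal B|\lesssim\eta^{-4}$, on that event
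\[
k_i\lesssim3^i\eta\Bigl(\eta^{-4}+\sum_{B\text{ tame}}(l(B)-1)_+\Bigr).
\]
Using $k_i^2\le2xk_i$ on $E_x$, we obtain
\[
\bE[k_i^2;E_x]\lesssim x^2\eta^{1000}+C^{i+1}x(\eta^{-3}+\eta^{3/4}x)\bP(E_x)\lesssim x^{-2}+C^{i+1}x^{2-1/500}\,\bP(E_x).
\]
Summation in $x$ and Jensen's inequality give \eqref{rec}.
\done

\subsection{Touching points}
Consider the clusters of $g$ either in $Q(95)$ or in $Q(95)\setminus Q(1)$. Call a cluster {\em long} if it crosses $Q(95)\setminus Q(94)$. A point of $Q(80)$, or of $Q(80)\setminus Q(2)$ in the second case, is {\em $\eta$-touching} if it lies within distance $\eta^2/2$ of two distinct long clusters of the same sign.

\begin{lemma}\label{touch}
For $\e^{1/10}\le\eta\le1$, outside an event of probability $O(\eta^{1/4})$, the $\eta$-touching points can be covered by $\eta^{-1/2}$ squares of side at most $\eta$.
\end{lemma}

\pf
Apply Lemma~\ref{merge} to the number $G$ of long positive clusters and to the bump of $Q(85)$ in layer $n$. By Lemma~\ref{arms}, $|\bE[G\,W(\theta)]|\lesssim1$. If a tame square with side between $\eta^2$ and $\eta$ contains a point that is touching for the positive sign, then it contributes at least $1$ to the sum. So the mean number of such squares is $O(\eta^{-1/4})$. The negative sign is treated in the same way. It remains to use Markov's inequality and Lemma~\ref{tame}.
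\done

\subsection{Paths with a single change of sign}
Let $g=\bar F_n$, and consider the square $[-4,4]\times[10,18]$. Given $y\in[10,11]$ and $\eta_*>0$, put $y'=28-y$. A {\em bridge} is a path in this square from height $y$ to height $y'$ on which $g$ has exactly one zero, with the following properties. Before the zero, $g>0$ and the height is less than $y'-\eta_*$. After the zero, $g<0$ and the height is greater than $y+\eta_*$.

\begin{lemma}\label{bridge}
There are absolute $c,\eta_*>0$, and a value $y$ from an absolute finite set, such that a bridge exists with probability at least $c$.
\end{lemma}

\pf
By Lemma~\ref{RSW} and independence, with probability at least $c$ there is a positive vertical crossing in $[-4,-1]\times[10,18]$ and a negative one in $[1,4]\times[10,18]$. Between them, a nodal arc joins the bottom of the square to the top. By Lemma~\ref{arms} with $t=13$, we may also assume that this arc traverses the band of heights $[13,14]$ at most $x$ times, where $x$ is an absolute integer.

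Let $m_i$, $0\le i\le x$, be the number of its traversals of the band $[10+i/x,18-i/x]$. Then $1\le m_0\le\dots\le m_x\le x$, so $m_i=m_{i+1}$ for some $i<x$. For some non-random $i$, this happens with probability at least $c$.

Put $y=10+i/x$, and take a traversal of $[y,y']$, oriented upwards. It contains only one traversal of the next band. So after first reaching the height $y'-1/x$, it never returns to the height $y+1/x$. Follow its positive side until that moment, and its negative side afterwards. This is a bridge with $\eta_*=1/(2x)$.
\done

We shall use this lemma for translated and turned squares, and with the signs reversed.

\section{Reversing the signs near a pivotal vertex}

\subsection{Records}
We use integer parameters $n_*+10\le n_0\le N/10$, put $d=3^{-n_*}$, and take $1\le H\le1/d$. They will be fixed in Section~9. The points of $d\bZ^2\cap\Lambda(H+5)$ are called {\em marks}.

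Let $V$ be the field of the indicator of $\bR^2\setminus\Lambda(H)$ in layer $0$, multiplied by $\e^{-3a}$. Then $V=0$ on $\Lambda(H-1)$, and $V\gtrsim\e^{-3a}$ outside $\Lambda(H+1)$. By \eqref{div}, $V$ is also the field of a function in layer $n\ge1$ with Lipschitz constant $O(3^n\e^{-3a})$. Hence $\|V\|_Q\lesssim\e^{-3a}3^{-n}$ for squares of generation $n$. We shall take $a$ so small that $\|V\|_Q\le1$ for $n\ge n_*$.

In Sections 8 and 9, $g$ is the interpolation of $F_{-\infty}+V$, in which $Y$ is replaced by $\lambda Y$, $0\le\lambda\le1$. We declare the vertices outside $\Lambda(H+4)$ positive. W.o.p.\ this changes no sign in $\Lambda(H+5)$.

For each nodal loop, write down the set of marks it encloses, and keep the sets with at least two elements. The resulting list, with multiplicities, is the {\em record} of $g$. It depends on finitely many signs. Fix a function $\Psi$ of the record with $|\Psi|\le1$. Let $\Delta_v\Psi$ be its increment when the sign at the vertex $v$ goes from negative to positive.

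\subsection{The pivotal measure}
Let $p_v$ be the density of $g(v)$ at zero. We define a measure on pairs (noise, vertex) by
\[
\bM=\sum_vp_v\,\bP(\,\cdot\,|\,g(v)=0)\otimes\delta_v .
\]
The values of $X_0$ at finitely many points have a smooth joint density. Conditioning on the other layers and differentiating, we get
\begin{equation}\label{russo}
\frac{\rm d}{{\rm d}\lambda}\,\bE\Psi=\int Y(v)\,\Delta_v\Psi\,{\rm d}\bM .
\end{equation}
Let $\varphi$ be a bump with source $\theta$ and coordinate $\zeta$, and let $\varphi(v)>0$. Fix the rest of the noise, and let $\zeta_v$ be the value of $\zeta$ at which $g(v)=0$. Then
\begin{equation}\label{coarea}
p_v\,\bE[G\,|\,g(v)=0]=\bE\Bigl[G\big|_{\zeta=\zeta_v}\,\frac{\|\theta\|}{\varphi(v)}\,\frac{e^{-\zeta_v^2/2}}{\sqrt{2\pi}}\Bigr].
\end{equation}

Let $Q_0$ be the square of generation $n_0$ containing $v$. We call $v$ and $Q_0$ {\em free} if $Q_0$ meets $\Lambda(H+1)$ and $Q_0(300)$ contains no mark. When $g(v)=0$, we call $v$ {\em four-armed} if at least four nodal rays starting at $v$ reach $\partial Q_0(200)$ without returning to $v$.

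For $Q\subset Q_0$, let $\bM_Q$ be the measure $\bM$ built from the conditional law given $\cO(Q)$, and restricted to the four-armed vertices of $Q$. Let $k_Q$ be the number of positive clusters that cross $Q(3)\setminus Q(2)$.

\begin{lemma}\label{mass}
{\rm(a)} If $v$ is free and its sign affects the record, then $v$ is four-armed.

\noindent{\rm(b)} The total mass of $\bM_Q$ is $\lesssim w_Q^{-1}\,\bE[k_Q\,|\,\cO(Q)]$.

\noindent{\rm(c)} Let $z$ be a mark, and let $Z$ be the square of generation $n_0-6$ centred at $z$. The $\bM$-mass of the event that $v\in Z$ and the sign at $v$ affects the record is $\lesssim(3^{-n_0}/d)^{c_0/2}$.

\noindent The same holds if a constant of absolute value at most $1$ is added to $g$.
\end{lemma}

\pf
(a) If at most two rays reach $\partial Q_0(200)$, then the sign at $v$ changes neither the nodal lines outside this square nor the way they are joined inside it. The square contains no mark, so the record does not change.

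(b) Use \eqref{coarea} with $\varphi_{Q,1/2}$. As $\zeta$ increases, each four-armed vertex that changes its sign joins, inside $Q(3)$, two of the $k_Q$ crossing clusters that were not joined before. This happens at most $k_Q$ times, and $k_Q$ does not depend on $\zeta$.

(c) Use \eqref{coarea} with $\varphi_{Z,1/2}$. Consider the nodal arcs in $Z(3)$ that end on $\partial Z(3)$ and meet $Z(2)$. Their endpoints do not depend on $\zeta$. The arcs cut $Z(3)$ into chambers of alternating signs. As $\zeta$ varies, the record depends only on the pairing of the endpoints and on the chamber containing $z$.

As in (b), the pairing changes at most $k_Z$ times. While it stays the same, a change of sign moves at most one arc, and moves it towards its negative side. So $z$ can only pass from a negative chamber to a positive one. Thus the record changes at most $2k_Z+1$ times. It does not change at all unless a nodal line joins $Z(2)$ to distance $d/2$ from $z$. Now apply the Cauchy--Schwarz inequality and Lemmas~\ref{arms} and~\ref{twoarms}.
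\done

\subsection{The main lemma}
Let $Q_0$ be free, and let $Q\subset Q_0$ have generation $n\le N/2$. Denote by $\Piv(Q)$ the event that at least four nodal lines cross the annulus $Q_0(200)\setminus Q(1)$. It holds whenever $Q$ contains a four-armed vertex.

Let $L-1$ be given by Lemma~\ref{regular} with $A=400$, and put $p=e^{-800}$. We call $Q$ {\em regular} if $h=V+\sum_{k<n}X_k$ satisfies $\|h\|_Q\le L$. We call it {\em active} if, in addition, $\bP(\Piv(Q)\,|\,\cO(Q))\ge p$.

\begin{lemma}\label{flip}
There is an absolute $c_1\in(0,1)$ with the following property. If $Q$ is active, then there is a weight $0\le u_Q\le1$, which does not depend on the core noise of $Q$, such that
\[
\int u_Q\,{\rm d}\bM_Q\ge c_1\int{\rm d}\bM_Q\qquad\text{and}\qquad\int u_Q\,Y(v)\,\Delta_v\Psi\,{\rm d}\bM_Q=0 .
\]
\end{lemma}

We condition on $\cO(Q)$, place the origin at the centre of $Q$, and use the units of Section~7. On $Q(99)$, the function $g$ is the interpolation of $h+F$, where $F=F_n$. Thus we are in case~(i). All the constants below are absolute, and all the choices are measurable in $\cO(Q)$. By Lemmas~\ref{mass}(b) and~\ref{arms}, the mass of $\bM_Q$ is $O(1)$. So for the first claim it suffices to show that $\int u_Q\,{\rm d}\bM_Q\gtrsim1$.

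\subsubsection{The background is bounded}
On $\Piv(Q)$ we have $t_+(Q)\le0\le t_-(Q)$ for the function $g$. This has probability at least $p$. By Lemma~\ref{tight}, $|h(0)|\lesssim1$. Hence $|h|\lesssim1$ on $Q(99)$.

\subsubsection{Separating the arms}
On $\Piv(Q)$, the crossing nodal lines cut $Q_0(200)\setminus Q(1)$ into at least four sectors. Two distinct lines border at most one common sector. So their positive sides, or their negative sides, belong to distinct clusters. Consequently, a point of $Q(80)\setminus Q(2)$ lying within $\eta^2/4$ of two crossing lines is $\eta$-touching in $Q(95)\setminus Q(1)$.

Fix a small $\eta$. By Lemma~\ref{touch}, with probability at least $p/2$, the event $\Piv(Q)$ occurs and there is $\rho\in[60,70]\cap\eta\bZ$ such that $\partial Q(\rho)$ has no $\eta$-touching point. Follow four consecutive crossing lines from the outside until they first hit $\partial Q(\rho)$, and push each slightly to its right. We get four paths of alternating signs. The endpoint of each is at distance at least $\eta^2/5$ from the other three paths.

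Cover the plane by cells of side $\eta^2/100$. Then there are non-random $\rho$ and cells $\Delta_1,\dots,\Delta_4$, placed counterclockwise on $\partial Q(\rho)$ at mutual distances at least $\eta^2/7$, such that the following event has probability at least $c$:
\begin{itemize}
\item[(A)] For each $j$, a path on which $(-1)^{j+1}g>0$ joins $\partial Q_0(200)$ to $\Delta_j$. It avoids the interior of $Q(\rho)$ and the $\eta^2/10$-neighbourhoods of the other three cells.
\end{itemize}
This event depends only on the noise outside $Q(55)$.

\subsubsection{The skeleton}
For $r=20$ and $r=40$, place a square of side $8$ at the midpoint of each side of $Q(r)$. In each of these eight squares, draw the two segments perpendicular to the side of $Q(r)$ that correspond to the heights $y,y'$ of Lemma~\ref{bridge}. Remove from $\partial Q(r)$ the parts lying between them. What remains, together with the segments, forms four {\em walls}, one around each corner.

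Number the half-diagonals of $Q$ counterclockwise. Let $\Gamma_j$ be the union of
\begin{itemize}
\item the $j$-th half-diagonal from $\partial Q(\frac1{10})$ to $\partial Q(55)$;
\item the two walls it meets;
\item the cell $\Delta_j$, and a curve in $Q(\rho)\setminus Q(55)$ joining the half-diagonal to $\Delta_j$.
\end{itemize}
We choose the curves disjoint, and away from $\partial Q(\rho)$ except at their ends. There are only finitely many skeletons.

Take an absolute $n_1$ so large that $\eta_1=3^{-n_1}$ is much smaller than $\eta_*$, $\eta^2$, and the distances between the $\Gamma_j$. We also require that $\eta_1$ be much smaller than the distance from the curves to the part of $\partial Q(\rho)$ outside the $\eta^2/20$-neighbourhoods of the cells. Let $\beta_j$ be the sum of two bumps:
\begin{itemize}
\item the bump, in layer $n+5$, of the $3^{-5}$-neighbourhood of $\Gamma_j\cap Q(4)$;
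\item the bump, in layer $n+n_1$, of the $5\eta_1$-neighbourhood of $\Gamma_j\setminus Q(3)$.
\end{itemize}
The supports of the $\beta_j$ are disjoint. In $Q(30)$, the quarter-turn permutes them cyclically. The $j$-th path in (A) avoids the support of $\beta_i$ for $i\ne j$.

We need two more events.
\begin{itemize}
\item[(B)] In each of the eight squares, $\bar F$ has a bridge, directed counterclockwise from some $\Gamma_j$ to $\Gamma_{j+1}$, whose first part has the sign $(-1)^{j+1}$.
\item[(C)] For $\bar F$, all squares $B\subset Q(90)$ of side $\eta_1$ satisfy $|t_\pm(B)|\le s_0$.
\end{itemize}
The eight bridge events and (A) are independent. So $\bP(\mathrm A\cap\mathrm B)\ge c_2>0$ by Lemma~\ref{bridge}. By Lemma~\ref{tight}, and since the layers $n,\dots,n+n_1-1$ are smooth, we can choose $s_0$ so that $\bP(\mathrm C)\ge1-c_2/100$.

\subsubsection{The shift}
Since $h$ is bounded and $\|h\|_Q\le L$, there is a source $\theta_1$ of bounded norm in layer $n$, supported in $Q(51)$, whose field equals $-h$ on $Q(50)$. Let $\theta_2$ be the source of $s_1\sum_j(-1)^{j+1}\beta_j$. Here $s_1$ is a constant exceeding $s_0+1$ plus the supremum on $Q(99)$ of $|h|$ and of the field of $\theta_1$. Put $\theta=\theta_1+\theta_2$. Let $g^*$ be the function $g$ computed from $W+\theta$.

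Let $E$ be the event that $\Piv(Q)$ holds and that each of the annuli $Q(29)\setminus Q(2)$ and $Q(50)\setminus Q(33)$ contains a circuit with at most four zeros of the field. We claim that
\begin{itemize}
\item {\em on $\mathrm A\cap\mathrm B\cap\mathrm C$, the function $g^*$ satisfies $E$.}
\end{itemize}
Indeed, by (C), every square of side $\eta_1$ meeting $\Gamma_j$ is surrounded by a circuit on which $(-1)^{j+1}g^*>0$. These circuits form a connected set. The $j$-th path in (A) keeps its sign under the shift and meets this set. This gives $\Piv(Q)$.

The two parts of each bridge also keep their signs, because each avoids the support of the bump of the opposite sign. They meet the connected sets along the two adjacent walls. So, for $r=20$ and $r=40$, we obtain a closed curve that winds once around $Q$ and carries four zeros. It contains the required circuit.

\subsubsection{The weight}
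Let $\bP^*$ be the law of $W+\theta$, and let $\varrho={\rm d}\bP^*/{\rm d}\bP$. Let $S$ be the transformation that changes the sign of the inner noise located in $Q(31)$, turns it by a right angle, and leaves the rest of the noise alone. The map $S^*\omega=\theta+S(\omega-\theta)$ has order four and preserves $\bP^*$. Choose a constant $c_3$ with $\bP^*\{\varrho>1/c_3\}\le c_2/100$, and put
\[
\mathcal E=\bigcap_{i=0}^3(S^*)^{i}\bigl(E\cap\{\varrho\le1/c_3\}\bigr),\qquad u_Q=c_3\varrho\,\mathbf 1_{\mathcal E}.
\]
Then $0\le u_Q\le1$. Moreover, $u_Q\bM_Q=c_3\mathbf 1_{\mathcal E}\bM_Q^*$, where $\bM_Q^*$ is built from $\bP^*$.

Let $\zeta$ be the coordinate of the bump $\varphi=\varphi_{Q,1/6}$, which is supported in $Q$. The event $E$ depends only on the field outside $Q(1)$. The source $\theta$ vanishes on the core noise and on layer $n+2$. The map $S$ sends the core noise to itself and $\zeta$ to $-\zeta$. Hence $u_Q$ depends neither on the core noise nor on $\zeta$.

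The event $\mathrm A\cap\mathrm B$ is $S$-invariant. Indeed, $S$ permutes the four inner bridge events and does not affect the field outside $Q(32)$. Therefore, with probability at least $c_2/2$, we have simultaneously $\mathrm A\cap\mathrm B\cap\mathrm C$, $W+\theta\in\mathcal E$, and $|\zeta|\le C$.

On this event, adding $4s_1\varphi$ to $g^*$ joins the two positive paths of (A) through the centre of $Q$. Subtracting $4s_1\varphi$ joins the two negative paths, and so separates the positive ones in $Q_0(200)$. In between, the positive paths become joined at a vertex of $\operatorname{supp}\varphi$. This vertex is four-armed, and the corresponding value of $\zeta$ is bounded. By \eqref{coarea}, $\int\mathbf 1_{\mathcal E}\,{\rm d}\bM_Q^*\gtrsim1$. This proves the first claim of the lemma.

\subsubsection{The cancellation}
On $Q(30)$, the mean of the field under $\bP^*$ changes its sign under the quarter-turn. So on $Q(30)$ the map $S^*$ turns both $g$ and $Y$ by a right angle and changes their signs. Outside $Q(32)$ it changes nothing. Let $v\in Q$, and let $v'$ be its image under the quarter-turn. Then $S^*$ carries $p_v^*\,\bP^*(\,\cdot\,|\,g(v)=0)$ to the same measure for $v'$. It preserves $\mathcal E$, and it replaces $Y(v)$ by $-Y(v)$.

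On $E$, the zeros on the inner circuit are exactly the points where the four lines of $\Piv(Q)$ cross it. Hence $v$ is four-armed if and only if four nodal rays from $v$ reach $\partial Q(29)$. So, on $\mathcal E$, the map $S^*$ takes four-armed vertices to four-armed vertices.

If $v$ is four-armed, then its four rays pass through the four zeros on the outer circuit. A positive value at $v$ joins the two positive arcs of that circuit inside it, and a negative value joins the two negative arcs. No mark lies inside the circuit. So the two resulting records, and with them $\Delta_v\Psi$, are determined by the field on and outside the circuit. This part of the field is not changed by $S^*$.

Thus $S^*$ preserves $\mathbf 1_{\mathcal E}\,\Delta_v\Psi\,\bM_Q^*$ and reverses $Y(v)$. The integral vanishes, and Lemma~\ref{flip} is proved.
\done

\section{The finest layer does not matter}

Define $\beta>0$ by $(1-c_1)^{N/80}=\e^\beta$, and put
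\[
\vartheta=\tfrac1{10}\min(\beta,\tfrac1{30}),\qquad n_0=\lfloor\vartheta N\rfloor,\qquad n_*=\lfloor c_0n_0/20\rfloor,\qquad H=d^{-c_0/4}.
\]
Thus $d$ and $1/H$ are absolute positive powers of $\e$, up to constant factors.

\begin{lemma}\label{irrelevant}
There is an absolute $\sigma_1>0$ such that the following holds for small $a$ and every admissible $Y$.

\noindent{\rm(a)} The total variation distance between the laws of the record for $\lambda=0$ and for $\lambda=1$ is $O(\e^{\sigma_1})$.

\noindent{\rm(b)} Outside an event of probability $O(\e^{\sigma_1})$, the record of $g+s$ is the same for all $|s|\le2\e^{1/30}$.
\end{lemma}

\pf
Outside $\Lambda(H+1)$, the densities $p_v$ are smaller than any power of $\e$, so these vertices can be ignored. Any other vertex that is not free lies in one of the squares $Z$ of Lemma~\ref{mass}(c). There are $O(d^{-3})$ marks, and $3^{-c_0n_0/2}\lesssim d^{10}$. So the non-free vertices that affect the record have total mass $O(d^6)$.

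By Lemmas~\ref{mass}(b) and~\ref{arms}, the free four-armed vertices have total mass
\[
m_0\lesssim H^29^{n_0}\le\e^{-3\vartheta}.
\]
The same bounds hold for $g+s$. The mean number of values of $s$ at which the record changes is the integral in $s$ of the mass of the vertices that affect it. So it is $O(\e^{1/30-3\vartheta})$, which proves (b).

To prove (a), we estimate the right-hand side of \eqref{russo}. Given $g(v)=0$, the variable $Y(v)$ is Gaussian with mean $O(\e^{-5a})$ and standard deviation at most $\e^{-2a}$. So, up to a negligible error, we may bound $|Y(v)|$ by $\e^{-6a}$. In particular, the non-free vertices contribute $O(\e^{-6a}d^6)$.

For a free $v$, let $Q_0\supset\dots\supset Q_J$ be the chain containing $v$, with $J=\lfloor(N/2-n_0)/7\rfloor\ge N/20$. Put $u_j=u_{Q_j}$ if $Q_j$ is active, and $u_j=0$ otherwise. Write
\[
1=\sum_{j<J}u_j\prod_{i<j}(1-u_i)+\prod_{j<J}(1-u_j).
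\]
The product $\prod_{i<j}(1-u_i)$ is $\cO(Q_j)$-measurable. By Lemma~\ref{flip}, each term of the sum contributes zero to \eqref{russo}. It remains to bound the integral of the last product over the free four-armed vertices.

Let $I$ be the number of active squares among $Q_0,\dots,Q_{J-1}$. Applying the first claim of Lemma~\ref{flip} for $j=J-1,\dots,0$, we get
\[
\int(1-c_1)^{-I}\prod_{j<J}(1-u_j)\,{\rm d}\bM\le m_0 .
\]
So the part where $I\ge J/4$ contributes at most $\e^\beta m_0\lesssim\e^{\beta/2}$.

Suppose that $I<J/4$. Then either $J/4$ of the squares are not regular, or $J/2$ of them are regular and not active. In addition, all the events $\Piv(Q_j)$ occur. For a fixed chain, this situation is an $\cO(Q_J)$-measurable event. By Lemma~\ref{regular} and \eqref{chain}, its probability is at most $e^{-400J}+p^{J/2}\lesssim\e^{18}$. There are $O(\e^{-3})$ chains, and $k_{Q_J}\lesssim\e^{-10}$. By Lemma~\ref{mass}(b), this part has mass $O(\e^5)$.

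Altogether,
\[
\Bigl|\frac{\rm d}{{\rm d}\lambda}\bE\Psi\Bigr|\lesssim\e^{-6a}\bigl(d^6+\e^{\beta/2}+\e^5\bigr).
\]
The exponents in the parentheses are absolute, so (a) follows when $a$ is small enough.
\done

\section{Assembling the pieces: proof of the theorem}

From now on, constants may depend on $a$, $f$ and $\chi$, while exponents remain absolute. Multiplying $f$ by a constant, we assume that $K(x)\sim c_a|x|^{-a}$. Given a large $R$, we take any $N$ with $R^{-1/2}\le\e\le9R^{-1/2}$.

\subsection{Reduction to layers}

\begin{lemma}\label{approx}
There is an independent smooth stationary Gaussian field $E_0$, all of whose derivatives have variance $O(R^{-C})$ for every $C$, such that $\widetilde f=R^{a/2}(f+E_0)(R\,\cdot)$ has the law of $F_{-\infty}+E$. Here $Y$ is admissible, $E$ is independent of the layers $X_k$ with $k\le N$, and w.o.p.\ $|E|\le\e^{1/30}$ on $\Lambda(10/\e)$.
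\end{lemma}

\pf
We work before rescaling. Put $\rho_1=\e R$, $\rho=\rho_1^{1/6}$ and $D=K-K_\rho$.

The function $K-K_1$ is integrable, so its Fourier transform is bounded. Near the origin, the Fourier transform of $K_1-K_\rho$ is $\gtrsim\min(\rho,1/|\xi|)^{2-a}$. So $\widehat D\ge0$ on a disk $\bD(\xi_0)$ that does not depend on $R$. Outside this disk, $\widehat D\ge-\widehat K_\rho$, and all the moments of $\widehat K_\rho$ there are $O(\rho^{-C})$ for every $C$. Let $E_0$ have the spectral density $\widehat D_-$. Then $f+E_0$ has the law of $X_{[\rho,\infty)}+\kappa_0*W_1$, where $\widehat\kappa_0=(\widehat D_+)^{1/2}$.

Next, $D\ge-C/\rho$ everywhere. For $|x|\le\sqrt\rho$ this follows from $K>0$, condition (2) and $K_\rho\lesssim\rho^{-a}$. For $|x|\ge\sqrt\rho$ it follows from condition (2) and $K_\rho\le c_a|x|^{-a}$.

We have $|D|\lesssim1$ everywhere, and $|D(x)|\lesssim|x|^{-2}$ for $|x|\ge\rho$. Hence, for $|\omega|\lesssim1/\rho_1$,
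\[
\|\widehat D(\cdot+\omega)-\widehat D\|_{L^2}\lesssim|\omega|^{1/2}\,\bigl\||x|^{1/2}D\bigr\|_{L^2}\lesssim\rho^{-3/2}.
\]
Split the frequencies at $|\xi|=\rho^{1/2}$ and use $\int|\xi|^2|\widehat D|\lesssim1$. We find that the $L^1$-norm of the same difference is $O(1/\rho)$. Since $(\sqrt s-\sqrt t)^2\le|s-t|$, we get $\|(e^{{\rm i}\omega\cdot x}-1)\kappa_0\|_{L^2}^2\lesssim1/\rho$. Averaging in $\omega$ gives $\int_{|x|>\rho_1/8}\kappa_0^2\lesssim1/\rho$.

Let $\kappa_1$ be $\kappa_0$ times a smooth radial cutoff that equals $1$ on $\bD(\rho_1/8)$ and is supported in $\bD(\rho_1/4)$. Then $\kappa_1*\kappa_1\ge-C\rho^{-1/2}$. Choose a smooth radial $\kappa_2\ge0$, supported in $\bD(\rho_1)$, with $\|\kappa_2\|_{L^2}^2\lesssim\rho^{-1/2}$ and $\kappa_1*\kappa_1+\kappa_2*\kappa_2\ge0$. A multiple of a fixed dilated bump will do. Put
\[
Y=X_{[\rho,\rho_1)}+\kappa_1*W_1+\kappa_2*W_2,\qquad E=(\kappa_0-\kappa_1)*W_1-\kappa_2*W_2 .
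\]
Then $f+E_0$ has the law of $X_{[\rho_1,\infty)}+Y+E$. The derivatives of $Y$ and $E$ have bounded variances, and $E$ has variance $O(R^{-1/24})$. A union bound over a fine net gives $|E|\le R^{-1/50}$ on $\bD(R^2)$ w.o.p. Rescaling yields the lemma.
\done

For a smooth stationary Gaussian process, each moment of the number of zeros on a unit interval is bounded in terms of the maximum of the one-point density and the expected supremum of a sufficiently high derivative~\cite[Theorem~3.6]{AW}. So the number of zeros of $\widetilde f$ on a segment of bounded length has $L^4$-norm $O(R)$. Thus $\widetilde f$ falls under case~(iii) of Section~7. The same bound holds for $f(R\,\cdot)$.

Take $\rho$ from the definition of the test function $\chi$. Call a nodal loop {\em relevant} if it meets $\bD(2\rho)$ and has diameter at least $s_*$, where $s_*=s_*(\rho)$ is small. Only relevant loops contribute to the sum $\cN(\chi)$. Each of them crosses one of a bounded number of fixed annuli. By Lemma~\ref{arms}, the number of relevant loops of $\widetilde f$ has a bounded second moment.

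The vector $(f(x),\nabla f(x))\in\bR^3$ is non-degenerate. So a union bound over a net shows that $|f|+|\nabla f|\ge R^{-C}$ on $\bD(R^2)$, outside an event of probability $O(R^{-100})$. Off this event, and w.o.p., the gradient flow along $f+tE_0$, $0\le t\le1$, moves the nodal lines of $f$ onto those of $f+E_0$, displacing points by at most $R^{-10}$; cf.~\cite[Section~6]{NS2}. On the exceptional events we use the $L^4$-bound for the number of zeros. We conclude that
\begin{equation}\label{second}
\text{the number of relevant loops of $f(R\,\cdot)$ has a bounded second moment.}
\end{equation}

\subsection{From loops to records}
For a set $S$ of marks, let $\widehat S$ be the union of the squares of side $d$ centred at its points. For a function $g$ that is positive near $\partial\Lambda(H+5)$, put $\Xi(g)=\sum_S\chi(\widehat S)$. The sum runs over the {\em distinct} sets in the record of $g$. We claim that, outside an event of probability $O(\e^c)$,
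\begin{equation}\label{close}
|\cN_R(\chi)-\Xi(\widetilde f+V)|\le\e^c .
\end{equation}
This follows from three observations, each of which holds outside such an event.

First, by Lemma~\ref{twoarms}, no nodal line of $\widetilde f$ joins $\bD(2\rho)$ to $\partial\Lambda(H-1)$. So $\widetilde f$ and $\widetilde f+V$ have the same relevant loops, and the other loops contribute to neither sum.

Second, consider the squares of side $d$ in $\Lambda(H)$ that lie within distance $d$ of a nodal line of diameter at least $s_*$. By Lemma~\ref{twoarms}, their total area has mean $O(H^2d^{c_0})=O(d^{c_0/2})$. This area bounds $|\Int\gamma\,\triangle\,\widehat S|$, where $\gamma$ is a relevant loop of $\widetilde f$, or the corresponding loop of $f(R\,\cdot)$, and $S$ is the set of marks enclosed by that loop of $\widetilde f$. We combine this with the Lipschitz property of $\chi$ and the bound on the number of relevant loops.

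Third, no two relevant loops enclose the same non-empty set of marks. Suppose that they do. They are nested, and we may assume that they bound a common nodal domain. The region between them contains no mark, so each of its points is within distance $d$ of one of the two loops. Every line that meets the interior of the inner loop contains a segment joining the two loops in this region. Such a segment contains a point within distance $d$ of both loops. Hence the points of this kind have a projection of length at least $s_*/2$ onto some line.

The outer side of the outer loop and the inner side of the inner loop lie in distinct clusters of the same sign. Cover $\Lambda(H)$ by $O(H^2)$ squares $Q$ of a fixed generation, so small that these clusters are long. The points just found are $\eta$-touching, with $\eta=C\sqrt d$. By Lemma~\ref{touch}, outside an event of probability $O(H^2\eta^{1/4})$, the projection of the touching points has length $O(H^2\eta^{1/2})$. Since $H^2\le d^{-1/20}$, this is a contradiction. The claim \eqref{close} is proved.

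\subsection{Passing to the lattice}
Let $\mathcal R^\pm(g)$ be the family of the sets of at least two marks that are cut out by a Jordan curve in $\{\pm g>0\}$. These families are monotone in $g$. A set belongs to the record if and only if it belongs to both of them.

The families $\mathcal R^\pm(g)$ are determined by the record. Indeed, the record gives the nesting and the signs of the nodal domains that surround at least two marks. A curve in such a domain can cut out exactly the unions of the sets of marks in its holes and of single marks lying in the domain.

W.o.p., $\widetilde f+V$ differs from the lattice function $g$ of Section~8, with $\lambda=1$, by at most $2\e^{1/30}$. On the event of Lemma~\ref{irrelevant}(b), monotonicity gives $\mathcal R^\pm(\widetilde f+V)=\mathcal R^\pm(g)$. Therefore $\Xi(\widetilde f+V)=\Xi(g)$.

\subsection{Convergence}
Let $\pi_N$ be the law of $\Xi(g)$ for $\lambda=0$. It depends only on $N$, $a$ and $\chi$. By \eqref{close}, the previous subsection and Lemma~\ref{irrelevant}(a), the law of $\cN_R(\chi)$ is within $O(\e^c)$ of $\pi_N$ in the L\'evy--Prokhorov distance, whenever $R^{-1/2}\le3^{-N}\le9R^{-1/2}$.

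The ranges of $R$ that correspond to $N$ and to $N+1$ overlap. So the sequence $\pi_N$ converges at a geometric rate. Hence $\cN_R(\chi)$ converges in law at the rate $O(R^{-\sigma})$, to a limit that does not depend on $f$. By \eqref{second}, the means converge too.

The point processes $\cN_R$ are tight. Indeed, the number of their relevant points is bounded in mean. Also, by Lemma~\ref{twoarms}, with probability close to $1$ and uniformly in large $R$, all these points are close to a fixed finite subset of the complete space $\mathfrak M$, namely to the unions of small grid squares in a large box. Test functions determine the law of a point process, so there is a unique limit $\cN^{(a)}$. It inherits translation and rotation invariance from $f$. It is dilation invariant because the convergence holds along all $R\to\infty$. The theorem is proved.
\done

\subsection{Proof of the corollary}
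Let $R=\sqrt A$ and $U_\gamma=R^{-1}\Int\gamma$. By stationarity,
\[
A\,\nu_f(A)=\bE\sum_\gamma\frac{|U_\gamma\cap[0,1]^2|}{|U_\gamma|}\,\mathbf 1_{\{|U_\gamma|>1\}} .
\]
Apply \eqref{second} with $2^{j/2}R$ in place of $R$. It shows that the mean number of the sets $U_\gamma$ that meet $[0,1]^2$ and have area between $2^{j-1}$ and $2^j$ is bounded, uniformly in $j\ge0$ and in large $R$. So the terms with $|U_\gamma|>\rho$, or with $|U_\gamma\cap[0,1]^2|<1/\rho$, contribute $O(1/\rho)$.

Replace the indicator by a Lipschitz function of the area lying between $\mathbf 1_{(1,\infty)}$ and $\mathbf 1_{(1-\delta,\infty)}$. By the theorem, the resulting mean has a finite limit $z(\delta)$ that depends only on $a$ and on this function. Then
\[
(1-\delta)z(\delta)\le\liminf_{A\to\infty}A\,\nu_f(A)\le\limsup_{A\to\infty}A\,\nu_f(A)\le z(\delta).
\]
Letting $\delta\to0$, we see that $z_a=\lim A\,\nu_f(A)$ exists and does not depend on $f$.

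Finally, choose $s$ so that $|\sum_{k<0}X_k|\le s-1$ on $\Lambda(5)$ with probability at least $\frac12$. By Lemma~\ref{RSW} and independence, with probability bounded away from zero this event occurs, $F_0>s$ on a circuit in $\Lambda(\frac32)\setminus\Lambda(1)$, and $F_0<-s$ on a circuit in $\Lambda(\frac92)\setminus\Lambda(4)$. By Lemma~\ref{approx}, a nodal line of $f(R\,\cdot)$ then separates the two circuits, up to a negligible event. It encloses $[0,1]^2$ and an area between $4$ and $81$. Hence $z_a>0$.
\done

\end{document}
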